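\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{mtheorem}{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\J}{\mathcal J}
\newcommand{\Li}{\mathcal L}
\newcommand{\En}{\mathcal E}
\newcommand{\pa}{\partial}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\Capa}{\operatorname{Cap}}

\title[Formation of Taylor cones]{Formation of Taylor cones in the motion of a charged liquid drop in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the free boundary Euler equations for a charged liquid drop in $\R^n$. For every sufficiently large $n$ we construct a bounded drop, with $C^\infty$ initial shape and velocity and with no external force, which develops a Taylor cone in finite time. The drop stays uniformly Lipschitz and keeps its topology. At the singular time both the opening angle and the electric field are those of Taylor's stationary solution. We also determine the blow-up rate and the profile of the tip. The case $n=3$ remains open.
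\end{abstract}

\maketitle

\section{Introduction and the main result}

\subsection{State-of-the-art}
A conducting drop is held together by surface tension and pulled apart by its charge. Taylor \cite{Tay} found that the two forces balance on a circular cone with one particular angle. Computations \cite{BT,GGS} indicate that an inviscid drop may sharpen into this cone in finite time, and Zubarev \cite{Zub} gave a formal self-similar description of the process.

Julin and La Manna \cite{JL} proved that in $\R^3$ a smooth solution can be continued as long as its shape is bounded in $C^{1,\alpha}$, its velocity is Lipschitz and its normal velocity is bounded in $H^2$. They regard the Taylor cone as the obstruction to replacing $C^{1,\alpha}$ by Lipschitz regularity, and they point out that Taylor's analysis does not show that the flow produces such a cone. To our knowledge this has not been proved in any dimension.

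Huang--Karakhanyan \cite{HK} study the Dirichlet--Neumann operator of a domain which is already conical. Without charge, the known singularities include self-intersection \cite{CCFGG,CS} and the collapse of a cavity \cite{LY}. The closest result is by Carballeira et al.\ \cite{CCGGP}, who construct self-similar planar capillary waves forming a corner of angle close to $\pi$. Their interface is unbounded and locally smooth, and formally the corner comes from the focusing of arbitrarily short waves arriving from infinity.

Here we show that a bounded smooth drop does form a Taylor cone, provided the dimension is large.

\subsection{Statement of the Main Theorem}
Let $U_\Omega$ be the capacitary potential of a bounded set $\Omega\subset\R^n$ and let $\Capa(\Omega)=\frac12\int|\nabla U_\Omega|^2$. Given $Q>0$ we put
\[
U=\sqrt Q\,(1-U_\Omega)/\Capa(\Omega).
\]
This function is harmonic outside $\Omega$, vanishes on $\pa\Omega$ and has flux $2\sqrt Q$. The system of \cite{JL} reads
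\begin{equation}\label{system}
\begin{cases}
\pa_tv+(v\cdot\nabla)v+\nabla p=0,\quad \Div v=0&\text{in }\Omega_t,\\
v\cdot\nu=V_t,\quad p=H-\frac12|\nabla U|^2&\text{on }\Sigma_t=\pa\Omega_t,
\end{cases}
\end{equation}
where $\nu$ is the outer normal, $V_t$ the normal velocity and $H$ the sum of the principal curvatures.

Write $d=n-1$, $x=(y,z)\in\R^d\times\R$ and $r=|y|$. There is a unique $\sigma>0$ such that $\{z>-\sigma r\}$ carries a positive harmonic function $U_0$ of degree $\frac12$ vanishing on the boundary. We normalize $U_0$ so that $H=\frac12|\nabla U_0|^2$. The set $\{z<-\sigma r\}$ is the \emph{Taylor cone}. For $n=3$ its half-angle is $49.3^\circ$.

For large $n$ we find in Theorem \ref{thm:static} a smooth convex solution $\{z<q(y)\}$ of $H=\frac12|\nabla U|^2$ with
\[
q=-\sigma r-r^{-\gamma}+O(r^{-2})\quad\text{as }r\to\infty,\qquad 1<\gamma\le1+O(1/n).
\]

\begin{mtheorem}
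There is $n_0$ such that for every $n\ge n_0$ there exist $Q,T>0$ and a $C^\infty$, irrotational, axially symmetric solution of \eqref{system} on $[0,T)$, with $\Omega_t$ bounded and diffeomorphic to a ball, which has the following properties.
\begin{enumerate}
\item[(i)] The surfaces $\Sigma_t$ are uniformly Lipschitz graphs along a fixed vector field. They converge uniformly to an embedded surface $\Sigma_T$, and they are bounded in $C^{1,1/4}$ outside every neighborhood of one point.
\item[(ii)] Near that point $\Omega_t=\{z<h(y,t)\}$, where
\[
\big|\nabla h(y,t)-\nabla q(y/\mu(t))\big|\le C(r+\mu(t))^{3/4},\qquad \mu(t)\simeq(T-t)^{\frac2{1+\gamma}}.
\]
\item[(iii)] At time $T$ the drop has a Taylor cone:
\[
h(y,T)=h(0,T)-\sigma r+O(r^{7/4}),\qquad |\nabla U|=|\nabla U_0(y,-\sigma r)|\,(1+O(r^{3/4}))\ \text{ on }\Sigma_T.
\]
\end{enumerate}
In particular, the curvature, the electric field and the $C^{1,\alpha}$-norm of the shape, for every $\alpha>0$, tend to infinity as $t\to T$.
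\end{mtheorem}

The dimension is used in an essential way. We do not prove the result for $n=3$, and we do not compute $n_0$. The solution is selected from a one-parameter family, and we make no claim about its stability or about Lipschitz bounds on its velocity. The tip is much smaller than the self-similar length $(T-t)^{2/3}$ of \cite{Zub}, so the blow-up is of type II.

\subsection{Overview of the proof and the structure of the paper}
The tip moves along the rescalings of $q$. Blow-up of this kind was constructed by Vel\'azquez \cite{Vel} for the mean curvature flow near the Simons cone, by Merle--Rapha\"el--Rodnianski \cite{MRR} for the supercritical Schr\"odinger equation, and by Bahouri--Marachli--Perelman \cite{BMP} for relativistic membranes, all in high dimensions. We take the general scenario from these works, and the final shooting argument is of the type used in \cite{Vel,MRR}. The idea of differentiating in time and recovering spatial regularity from elliptic estimates is taken from \cite{JL,Shw}.

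The natural parameter of the tip is $b=\mu^{1+\gamma}$. We show that $\ddot b$ stays close to $2$, so that for a suitable initial speed $b$ and $\dot b$ vanish at the same time. To control $\ddot b$ we estimate the energy of $K\approx0.45\,n$ time derivatives. This energy may grow, but the slope of the cone is $O(n^{-1/2})$, and this limits the growth to $(T-t)^{-o(1)K}$. Integrating in time about $n/100$ times removes the loss. Elliptic estimates then trade the remaining time derivatives for integrability, down to the level where $\ddot b$ can be read off.

In \textbf{Section 2} we study the linearization at the cone, and in \textbf{Section 3} we construct $q$. \textbf{Section 4} contains elliptic estimates which are uniform in $\mu$, and \textbf{Section 5} the initial data. The a priori estimates are proved in \textbf{Sections 6--8}, and the Main Theorem in \textbf{Section 9}.

\section{Notation and preliminary results}

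All sets and solutions are invariant under rotations of $y$, and $d$ is large. We denote absolute constants by $C_0$, and $o(1)$ refers to $d\to\infty$. Constants $C$ may depend on $d$, but not on the small parameters $\mu$ and $R$ introduced below.

\subsection{The hodograph transform}
Where $U_z>0$ we write the level set $\{U=u\}$ as $z=Z(y,u)$, $u\ge0$. Area minus field energy becomes
\[
\J_0(Z)=\int_{u=0}\sqrt{1+|\nabla_yZ|^2}\,dy-\iint\frac{1+|\nabla_yZ|^2}{2Z_u}\,dy\,du.
\]
With $\tan\phi=U_r/U_z$, and with $\nabla$ the gradient in $x$ in the bulk integrals,
\begin{align}
\J_0'(Z)[g]&=\int_{u=0}\big(H-\tfrac12|\nabla U|^2\big)g\,dy-\int U_z\,\Delta U\,g\,dx,\notag\\
\J_0''(Z)[g,g]&=\int_{u=0}\cos^3\phi\,|\nabla_yg|^2\,dy-\int U_z^2|\nabla g|^2\,dx.\label{second}
\end{align}
Under a variation $\xi$ of $Z$ we have $\delta U_z=-U_z\xi_z$ and $\delta\nabla g=-g_z\nabla\xi$. Hence
\begin{equation}\label{third}
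|\J_0'''(Z)[\xi,g,g]|\le C_0\int_{u=0}|\nabla_y\xi||\nabla_yg|^2\,dy+C_0\int|\nabla\xi|\,U_z^2|\nabla g|^2\,dx.
\end{equation}
Critical points are preserved by $Z\mapsto\mu Z(y/\mu,u/\sqrt\mu)$, and degrees of homogeneity refer to the dilation $(y,u)\mapsto(\mu y,\sqrt\mu\,u)$. We denote the transform of $U_0$ by $Z_0$ and put $\Li_0=\J_0''(Z_0)$.

\subsection{Weighted norms}
For $\mu\ge0$ let
\[
\rho=\mu+r+u^2,\qquad Dg=(\nabla_yg,\rho^{-1/2}g_u),\qquad dm=\rho^{-1/2}dy\,du.
\]
From now on $g=O(w)$, for a weight $w$, means $|(\rho D)^lg|\le C_lw$ for all $l$. For $e>0$ we put
\[
\|g\|_e=\|\nabla_yg\|_{L^{d/e}(u=0)}+\|Dg\|_{L^{d/e}(dm)}.
\]
For $e\le0$ we let $\|g\|_e$ be the supremum, over the regions $\rho\simeq2^i$, of $2^{ie}$ times the $C^{1/4}$-norm of $Dg$ on the region dilated to unit size. In both cases $\|g\|_e$ measures a bound $|Dg|\lesssim\rho^{-e}$. A source is a functional
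\[
\zeta\mapsto\int_{u=0}F_0\cdot\nabla_y\zeta\,dy+\int F_1\cdot D\zeta\,dm,
\]
and $\|\cdot\|_e^*$ is the infimum of the same norms of $(F_0,F_1)$.

The operator $\Li_0$ is elliptic. Its boundary equation is a second order elliptic equation for the trace, in which the flux is a first order term. We call $\lambda\in\mathbb C$ a \emph{root} if $\Li_0g=0$ has a nonzero solution of degree $\lambda$. We use the following facts on conical points \cite{KMR,MP}.
\begin{enumerate}
\item[(K1)] If there is no root on $\operatorname{Re}\lambda=1-e$, then $\Li_0$ is an isomorphism for the norms $\|\cdot\|_e$, $\|\cdot\|_e^*$ with $\mu=0$, functions being taken modulo constants. The inverses for two values of $e$ differ by the solutions belonging to the roots in between.
\item[(K2)] Let $\mu=1$ and consider an elliptic operator of the same form whose coefficients tend to those of $\Li_0$ at infinity. For such $e$ it has closed range and finite dimensional kernel. The growth rate of a solution at infinity can be lowered across any strip without roots. If the coefficients converge at a power rate, crossing a simple root gives a multiple of the homogeneous solution plus a term of lower degree.
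\end{enumerate}
The same holds for the Dirichlet problem and for expansions at the vertex. Sources in divergence form are reduced to more regular ones by first solving on the sets of a dyadic cover.

\begin{lemma}\label{lem:roots}
We have $d\sigma^2\le0.82$. The first positive root of the Dirichlet problem is $1$ and the second exceeds $\frac52$. The only roots of $\Li_0$ with $1-\frac d2\le\operatorname{Re}\lambda\le2$ are $0$ and $-\gamma$. They are simple and $1<\gamma\le1+C_0/d$.
\end{lemma}

\begin{proof}
A harmonic function of degree $a$ corresponds to the eigenvalue $a(a+d-1)$ on the sphere. The Rayleigh quotient of $(\sqrt d\,z+0.9)_+$, divided by $d$, tends to $P/(1.81P+0.9P')<\frac12$. Here $P<1$ and $P'>0.26$ are the Gaussian distribution function and density at $0.9$. This gives the bound on $\sigma$.

The solutions of degree $\lambda$ of the bulk equation are $g=v/\pa_zU_0$, with $v$ harmonic of degree $\lambda-\frac12$. The zero set of $dz^2-r^2$ divides the cross-section of $\{z>-\sigma r\}$ into a nodal domain of this harmonic polynomial and a proper subset of another one. By Sturm comparison the second Dirichlet degree of $v$ exceeds $2$.

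Put $\Lambda=\lambda(\lambda+d-2)$ and let $m=(\pa_zU_0)^2$ on the cross-section. There the bulk equation is $\Div(m\nabla g)+\Lambda mg=0$. Let $\Lambda_i$ be its Dirichlet eigenvalues, so that $\Lambda_1=d-1$. They give no roots, since the eigenfunctions have zero trace and nonzero flux. For other $\Lambda$ normalize $g=1$ on the boundary. The flux is $\Lambda\int mg$. Expanding $g$ in eigenfunctions, the boundary equation becomes
\[
\Lambda(1-\kappa)=0,\qquad \kappa=\sum_i\frac{a_i}{\Lambda_i-\Lambda},\quad a_i>0.
\]
Thus $\Lambda$ is real at every root. Moreover $\kappa$ is strictly increasing in $\Lambda$ between the poles, and convex for $\Lambda<\Lambda_1$.

If $g=r^\lambda G(z/r)$, then \eqref{second} and $H=\frac12|\nabla U_0|^2$ give
\[
\kappa(\lambda)=\frac{2(d-1)\sigma}{\lambda(\lambda+d-2)}\Big((1+\sigma^2)\frac{G'}{G}(-\sigma)+\lambda\sigma\Big).
\]
Write $U_0=r^{1/2}t(z/r)$ and $t_i=t^{(i)}(-\sigma)$. Then $t_0=0$ and
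\[
(1+\sigma^2)t_{i+2}+(d-2-2i)\sigma t_{i+1}+(\tfrac12-i)(d-\tfrac32-i)t_i=0.
\]
For $\lambda=-1,-2$ we take $v=\pa_z^2U_0$ and $v=\pa_z^3U_0$, and for $\lambda=2$ we take $v_z=U_0$. We obtain
\[
\kappa(-1)=\frac{(d-1)\big(d-\frac52-(d-\frac32)\sigma^2\big)}{(d-2)(d-3)},\quad
\kappa(-2)=\frac{3d\sigma^2}{2d\sigma^2+1}+o(1),\quad \kappa(2)=(d-1)\sigma^2.
\]
Hence $1<\kappa(-1)\le1+C_0/d$, $\kappa(-2)\le0.94$ and $\kappa(2)<1$. The claim follows by monotonicity and convexity.
\end{proof}

We let $Y$ be the solution of $\Li_0Y=0$ with $Y(y,0)=-r^{-\gamma}$ and of degree $-\gamma$. We put $\theta=\frac12(1+\gamma)$ and $\vartheta=\theta+\frac1d$, so that $1<\theta<\vartheta\le1+C_0/d$.

\section{A smooth stationary solution}

\begin{theorem}\label{thm:static}
There are a smooth radial function $q$, with $q''(r)<0$ for $r>0$, and a positive harmonic function $U$ in $\{z>q\}$ such that $U=0$ and $H=\frac12|\nabla U|^2$ on the boundary. Moreover the following hold.
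\begin{enumerate}
\item[(a)] Every radial $\eta\in C_c^{0,1}(\R^d)$ has an extension $g$, supported in $\{z-q\le r/d\}$ above the support of $\eta$, with $\int U_z^2|\nabla g|^2\,dx\le C_0d^{-1/2}\int|\nabla\eta|^2\,dy$.
\item[(b)] The function $\omega=(x\cdot\nabla U-\frac12U)/U_z$ satisfies $\sup|\nabla\omega|=o(1)\sqrt d$. Also $\sup r|q''|=o(1)$.
\item[(c)] The transform of $U$ is $Z_1=Z_0+Y+O(\rho^{-2})$ at infinity.
\end{enumerate}
\end{theorem}

\begin{proof}
\textbf{Step 1: Potentials of convex graphs.}
Let $\mathcal C$ be the set of nondecreasing functions $s:(0,\infty)\to[0,\sigma]$. It is convex and compact in $L^1_{loc}$. Given $s\in\mathcal C$ let $q'=-s$. By the boundary Harnack principle \cite{CSa}, the positive harmonic function $U$ in $\{z>q\}$ with zero boundary values is unique up to a factor. After normalization it therefore depends continuously on $s$.

Let $E=|\nabla U|$ and $A=\frac12r^dE^2$. In the $(r,z)$-plane define $F$ by $F=0$ on the axis and
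\[
dF=r^{d-1}\big(\tfrac12(U_z^2-U_r^2)\,dr-U_rU_z\,dz\big).
\]
This form is closed, and $dF=A\,dr/r$ along the level sets of $U$. A direct calculation shows that $\psi=A-(d-1)F-\frac12r^{d-1}UU_r$ satisfies
\begin{equation}\label{conj}
\psi_r=r^{d-1}U_z^2\omega_z,\qquad \psi_z=-r^{d-1}U_z^2\omega_r.
\end{equation}
Put $w(r)=r^{1-d}F(r,q(r))$. Along the boundary $\psi=r^dw'$ and $d\omega/dr=rs'$. The equation $H=\frac12E^2$ is equivalent to $\sin\phi=w$.

We claim that
\begin{equation}\label{signs}
0\le U_r\le\sigma U_z,\qquad \psi\ge0,\qquad w\text{ is nondecreasing}.
\end{equation}
Suppose first that $q$ is smooth and equals $-\sigma r$ for large $r$. Then $U=cU_0+O(|x|^{3/2-n})$, and the first claim follows from the maximum principle for the derivatives of $U$. The function $\psi$ vanishes on the axis and at infinity. By \eqref{conj} it solves an elliptic equation without zero order term, and $\pa_\nu\psi\le0$ on the boundary. Hopf's lemma gives $\psi\ge0$, and hence $w'\ge0$.

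By a \emph{unit disc} we mean a disc with center $(r,z)$ and radius $r/d$, rescaled to radius one. There $U$ solves a planar equation with bounded drift, and the boundary has small Lipschitz constant. Consider a disc centered on the boundary and let $U^+=U(r,q(r)+r/d)$. A barrier gives $|\nabla U|\le C_0U^+\operatorname{dist}^{-1/4}$ in the rescaled variables, and the flux of $U$ through a unit arc is at least $U^+/C_0$. Since $|\nabla F|=\frac12r^{d-1}E^2$, we obtain
\begin{equation}\label{holderw}
[\log w]_{C^{1/2}}\le C_0\quad\text{on unit discs}.
\end{equation}
By Harnack's inequality also $w\simeq(U^+)^2/r$, with constants depending on $d$. The same bounds show that $w$ depends continuously on $s$. Thus \eqref{signs} holds on all of $\mathcal C$ by approximation.

\textbf{Step 2: A truncated problem.}
Let $w_*=\sin\arctan\sigma$ and normalize $U$ by $w(1)=w_*/2$. By Schauder's theorem the map $s\mapsto\tan\arcsin\min\{w,w_*\}$ has a fixed point in $\mathcal C$.

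For this fixed point $s(1)<\sigma$. Comparison with a flatter cone gives $U\le C\operatorname{dist}(x,\text{tip})^a$ near the tip, for some $a>\frac12$. Hence $w\le Cr^{2a-1}$, so $q$ is $C^{1,\alpha}$. By Schauder estimates $q$ is smooth where $w<w_*$. Moreover $s(\infty)=\sigma$. Otherwise the Phragm\'en--Lindel\"of principle in a flatter cone would make $w$ unbounded.

\textbf{Step 3: Proof of (a).}
With $\bar\pa=\pa_r+i\pa_z$, the function $f=\log E+i\phi$ satisfies
\begin{equation}\label{CR}
\bar\pa f=-i\,\frac{d-1}r\,\sin\phi\;e^{-i\phi}.
\end{equation}
By \eqref{signs} we have $0\le\phi\le d^{-1/2}$. By \eqref{holderw} the boundary values of $\phi$ are bounded by $C_0d^{-1/2}$ in $C^{1/2}$. Therefore $[f]_{C^{1/2}}\le C_0d^{-1/2}$ on all unit discs. Along every level set of $U$,
\begin{equation}\label{average}
\frac FA=\int_0^1\frac{E^2(tr)}{E^2(r)}\,t^{d-1}\,dt,\qquad\text{and so}\qquad\Big|d\,\frac FA-1\Big|\le C_0d^{-1/2}.
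\end{equation}
Thus $E^2\le C_0\sqrt d/r$ in the layer $z-q\le r/d$, as long as $w\le w_*$. For $\eta$ supported in $\{w\le w_*\}$ take $g=\eta(y)\,(1-d(z-q)/r)_+$. Then
\[
\int U_z^2|\nabla g|^2\,dx\le C_0d^{-1/2}\int\Big(|\nabla\eta|^2+\frac{d^2\eta^2}{r^2}\Big)dy,
\]
and Hardy's inequality gives (a) for such $\eta$.

\textbf{Step 4: The truncation is not active.}
Suppose that $w$ reaches $w_*$ at a finite radius. Translate so that $q=-\sigma r$ from there on. Then $q\in C^{1,1}$, and the trace $\eta=q-rq'$ of $\omega$ is nonzero and supported in $\{w\le w_*\}$. The function $\omega$ solves $\Div(U_z^2\nabla\omega)=0$ and decays like $|x|^{1-d}$, so it is the extension of $\eta$ of least energy. By \eqref{conj},
\[
\iint U_z^2|\nabla\omega|^2r^{d-1}\,dr\,dz=\int\psi\,d\eta=\int\cos^3\phi\,(\eta')^2r^{d-1}\,dr.
\]
This contradicts Step 3. Hence $w<w_*$ and $H=\frac12E^2$ everywhere. Now \eqref{conj} gives $\pa_\nu\psi=-E^2\psi$. By Hopf's lemma $\psi>0$ on the boundary for $r>0$, that is, $q''<0$.

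\textbf{Step 5: Proof of (b).}
On unit discs the derivative of $\log w$ is, up to a smooth factor, $A/(dF)-1+1/d$, where $dF$ now means $d\cdot F$. By Step 3 it is bounded by $C_0d^{-1/2}$ in $C^{1/2}$. Hence $\sqrt d\,f$ is bounded in $C^{1,1/2}$ modulo real constants.

Take any sequence of centers and let $d\to\infty$. By \eqref{CR} the imaginary part of a limit of $\sqrt d\,f$ is a bounded solution of $\phi_{rr}+\phi_{zz}+\phi_r=0$. It is defined in the plane, or in a horizontal half-plane with constant boundary values. By odd reflection and Fourier transform it is constant. Then \eqref{CR} shows that the real part does not depend on $r$.

Consequently the derivative of $\log E$ along the level sets is $o(1)d^{-1/2}$ on all unit discs, and the error in \eqref{average} improves to $o(1)d^{-1/2}$. By \eqref{signs},
\[
0\le\psi\le A-(d-1)F=o(1)d^{-1/2}A.
\]
On the boundary this gives $r|q''|=o(1)$. The gradient estimate for $\psi$ on unit discs, with the boundary condition of Step 4, gives $|\nabla\psi|=o(1)\sqrt d\,A/r$. Now (b) follows from \eqref{conj}.

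\textbf{Step 6: Proof of (c).}
Since $w\to w_*$, the blow-downs of $U$ converge to $U_0$, smoothly away from the vertex. Thus $g=Z-Z_0$ satisfies $Dg\to0$ and solves an equation as in (K2). By Lemma \ref{lem:roots}, $g=O(\rho^{1/4})$. As $\Li_0g$ is quadratic in $Dg$, two applications of (K1) give $g=c_0+c_1Y+O(\rho^{-2})$. We translate so that $c_0=0$.

By (a) and \eqref{second}, a finite energy solution of the linearized equation is constant. The function $\omega$ generates the scaling, so it is a nonconstant solution. If $c_1=0$, it has finite energy by (K2), which is impossible. Since $s\le\sigma$ we get $c_1>0$, and we rescale so that $c_1=1$.
\end{proof}

We put $b=\mu^{2\theta}$ and $Z_b=\mu Z_1(y/\mu,u/\sqrt\mu)$. By (c),
\begin{equation}\label{family}
Z_b=Z_0+bY+O(\mu^3\rho^{-2})\ \ (\rho\ge2\mu),\qquad \pa_bZ_b=O(\rho^{-\gamma}),\qquad \pa_b^iZ_b=O(b^{-i}\mu^3\rho^{-2})\ \ (i\ge2).
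\end{equation}
The argument of Step 6 also shows that
\begin{equation}\label{kernel}
\text{the solutions of }\J_0''(Z_b)g=0\text{ with }g=O(\rho^2)\text{ are spanned by }1\text{ and }\pa_bZ_b.
\end{equation}
Fix a nonzero function $\varphi\ge0$ in $C_c^\infty(1,2)$ and set
\[
\ell_\mu(g)=\mu^{-d}\int\varphi(r/\mu)\,\pa_rg(y,0)\,dy.
\]
Since $q''<0$, the number $\ell_\mu(b\,\pa_bZ_b)$ is a nonzero constant.

\section{Elliptic estimates}

\subsection{The reference drop}
Let $\Phi_Y$ be the harmonic function of degree $1-\gamma$ in the Taylor cone with $(\pa_z+\sigma\pa_r)\Phi_Y=Y$ on the boundary. It exists because the Neumann problem has no root in $(2-n,0)$. By Lemma \ref{lem:roots} there is $Y_*$ of degree $3-\gamma$ such that $\Li_0Y_*$ is the boundary source $-2\Phi_Y$. This term will produce the acceleration $\ddot b=2$.

Fix a drop $\Omega_*$ of the topological type of a ball, smooth away from the origin and equal to $\{z<(Z_0+Y_*)(y,0)\}$ near it. At the origin its potential is asymptotic to a positive multiple of $U_0$. We fix $Q$ so that this multiple is one. The function $Z_0+Y_*$ solves the bulk equation up to a quadratic error, and the next Dirichlet root exceeds $\frac52$. Hence the transform of the potential $U_*$ satisfies
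\begin{equation}\label{Zstar}
Z_*=Z_0+Y_*+O\big((r+u^2)^{5/2}\big).
\end{equation}

Using the flow of a transversal field we choose coordinates $(y,z)\in\Gamma\times\R$ near $\pa\Omega_*$, with $\Gamma$ a smooth closed hypersurface. We take them Euclidean near the origin and reparametrize $z$ so that $dx=dy\,dz$. Drops are graphs $z=h(y)$. Since $\pa_zU_*>0$ near $\pa\Omega_*$, the pair $(y,u)$ gives coordinates on a collar $\{0\le U_*\le3u_0\}$.

To describe the whole exterior, extend $Z_*$ to a compactly supported function on $\Omega_*^c$. Take a cut-off $\chi_0(u)$ equal to $1$ for $u\le u_0$ and to $0$ for $u\ge2u_0$. A function $Z=Z_*+\xi$ on $\Omega_*^c$ determines a drop and a function $U$ by
\[
U(x+\chi_0\xi\,\pa_z)=U_*(x)-(1-\chi_0)\xi.
\]
For $u\le u_0$ this is the hodograph transform. We put
\[
\J(Z)=\mathcal H^d(\pa\Omega)-\frac12\int|\nabla U|^2\,dx+2\sqrt Q\,U(\infty).
\]
Near the tip $\J$ has the same integrand as $\J_0$, and outside the collar its integrand is quadratic. Let $Z(h)$ describe the graph of $h$ with its true potential. It is critical for variations which vanish on $\Gamma$, and $V(h):=\J(Z(h))=\mathcal H^d(\pa\Omega)+Q/\Capa(\Omega)$.

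For $\eta$ of mean zero let $\Phi_\eta$ be harmonic in $\Omega$ with $\pa_\nu\Phi_\eta\,d\mathcal H^d=\eta\,dy$. Put $M(h)[\eta,\zeta]=\int_\Omega\nabla\Phi_\eta\cdot\nabla\Phi_\zeta$. We write the derivatives of $M$ in $h$ as $M^{(l)}[\eta_1,\dots,\eta_l;\eta,\zeta]$, and call the last two slots \emph{kinetic}. We consider, for volume preserving $h(t)$,
\begin{equation}\label{eq}
\frac d{dt}M[\dot h,\zeta]-\frac12M'[\zeta;\dot h,\dot h]+V'[\zeta]=\int_\Gamma f\zeta\,dy\qquad\text{for all $\zeta$ of mean zero}.
\end{equation}
The left hand side is $\int\mathcal P(h)\zeta\,dy$, where $\mathcal P(h)=\pa_t\Phi+\frac12|\nabla\Phi|^2+H-\frac12|\nabla U|^2$ and $\Phi=\Phi_{\dot h}$. Thus for $f=0$ the field $v=\nabla\Phi$ solves \eqref{system}. We use the force $f$ only to prepare the initial data.

\begin{lemma}\label{lem:local}
For smooth data and smooth $f$, equation \eqref{eq} has a unique smooth local solution. It depends continuously on the data and on $f$ in $C^\infty$, and the existence time is locally bounded from below.
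\end{lemma}

\begin{proof}
We follow the Nash--Moser argument of \cite{Lan,MZ}. In the variables $\eta=\delta h$ and $\chi=\delta(\Phi|_\Sigma)-\Phi_z\eta$, the linearization at any smooth path is
\[
\big(\pa_t\eta+\Div(X\eta)-G\chi,\ \ \pa_t\chi+X\cdot\nabla\chi+(V''+a)\eta\big).
\]
Here $X$ and $a$ are smooth and $G=M^{-1}$ is the Dirichlet--Neumann operator. The operators $G$ and $V''$ are symmetric and elliptic of orders one and two, with positive principal symbols, and they depend tamely on $h$. The charge only adds to $V''$ a symmetric operator of order one. Hence
\[
\langle G\chi,\chi\rangle+\Big(\int\chi\Big)^2+\langle(V''+C)\eta,\eta\rangle
\]
satisfies Gr\"onwall's inequality. Commuting with powers of $GV''$ gives tame estimates of all orders, and duality gives solvability. The claim follows from \cite[III.1.1.1]{Ham}, applied near the formal Taylor series of the solution.
\end{proof}

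\subsection{Uniform estimates}
Fix a cut-off $\chi(y,u)$ at the origin and set
\[
\bar Z_b=Z_*+\chi\,(Z_b-Z_0).
\]
We extend $\rho$ so that $\rho\simeq1$ away from the tip. There we add to $\|\cdot\|_e$ the usual $W^{1,d/e}$- or $C^{1,1/4}$-norms, up to a large sphere, and similarly for sources. All sources are supported in the collar. Outside it solutions are bounded harmonic functions with zero flux. For functions on $\Gamma$, $\|\cdot\|_e$ is the $W^{1,d/e}$-norm and $\|\cdot\|^*_e$ is the $W^{-1,d/e}$-norm modulo constants. Note that the $C^{-1/4}(\Gamma)$-norm controls $\|\cdot\|^*_{-3/4}$, and the $C^{-3/4}(\Gamma)$-norm controls $\|\cdot\|_0^*$.

We call $h$ \emph{admissible} if $\|Z(h)-\bar Z_b\|_0\le\varepsilon_0$ for some small $b$. We use the next three lemmas for finitely many exponents only, and we fix $\varepsilon_0$ small enough for all of them.

\begin{lemma}\label{lem:linear}
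Let $h$ be admissible. Let $\Li$ be $\J''(Z(h))$, or the average of $\J''$ over the segment from $\bar Z_b$ to $Z(h)$. If $\Li g=f$ up to a constant boundary source, then
\begin{align*}
\|g\|_e&\le C(\|f\|_e^*+\|g\|_{L^1})&&\text{for }2\theta<e\le\tfrac d2,\\
\|g\|_e&\le C(\|f\|_e^*+\|g\|_{L^1}+\mu^e|\ell_\mu(g)|)&&\text{for }e\in\{-\tfrac34,0,\tfrac38,\tfrac32\}.
\end{align*}
\end{lemma}

\begin{proof}
For $\J_0''(Z_1)$ and compactly supported $g$ the estimates hold without the $L^1$-term, by (K2), Lemma \ref{lem:roots} and \eqref{kernel}. Indeed $\pa_bZ_b$ has finite norm only when $e<2\theta$, and then it is detected by $\ell_1$. By scaling they hold for $\J_0''(Z_b)$ with the same constant.

On $\{\rho\le2r_1\}$ the coefficients of $\Li$ differ from those of $\J_0''(Z_b)$ by at most $C(\varepsilon_0+r_1^{3/4})$. For a fixed small $r_1$ we may therefore apply the estimates to $g$ cut off at $\rho\simeq r_1$. Elsewhere we use the local elliptic estimates. The commutators are of lower order and supported away from the tip, so they are bounded by $\delta\|g\|_e+C_\delta\|g\|_{L^1}$ for any $\delta>0$. The constant source obeys the same bound, up to $C\|f\|_e^*$, as we see by testing with a fixed function supported away from the tip.
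\end{proof}

\begin{lemma}\label{lem:multi}
Let $h$ be admissible.
\begin{enumerate}
\item[(i)] If $e_i>0$ and $\sum e_i\le e\le\frac d2$, then
\[
\|Z^{(l)}(h)[\eta_1,\dots,\eta_l]\|_e+\|V^{(l+1)}[\eta_1,\dots,\eta_l,\cdot]\|_e^*\le C\prod\|\eta_i\|_{e_i}.
\]
\item[(ii)] If $2\theta<e\le\frac d2$, then $\|\eta\|_e\le C(\|V''[\eta,\cdot]\|_e^*+\|\eta\|_{H^1})$.
\item[(iii)] If $0<e_i<d$, $e_i>1$ in the kinetic slots, and $\sum e_i\le d+3$, then
\[
|M^{(l)}[\eta_1,\dots,\eta_l;\eta_{l+1},\eta_{l+2}]|\le C\prod\|\eta_i\|_{e_i}.
\]
In a kinetic slot $\|\eta\|_e$ may be replaced by $\|\eta\|_{L^{d/(e-1)}}$, and for $e=\frac{d+3}2$ by $\|\eta\|_{H^{-1/2}}\simeq M[\eta,\eta]^{1/2}$. If the exponents of all slots but one add up to at most $2+\alpha$, with $0<\alpha<1$, then as a functional of the remaining slot the form is bounded in $C^{-\alpha}$ by the product of the other norms.
\end{enumerate}
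\end{lemma}

\begin{proof}
Extend $\eta$ by mollifying it at the scale $|z-h(y)|$ and cutting off. By the maximal function inequality the extension $\tilde\eta$ satisfies $\|\tilde\eta\|_e+\|\tilde\eta\|_{W^{1,n/e}}\le C\|\eta\|_e$.

If $\zeta=0$ on $\Gamma$, then $-\J''[\zeta,\zeta]=\int|\nabla\delta U|^2$, where $\delta U$ is the corresponding variation of the potential. So the Dirichlet problem is uniformly solvable for $e=\frac d2$. It has no roots in $(1-d,1)$, and the proof of Lemma \ref{lem:linear} extends this to $0<e\le\frac d2$. We obtain (i) by induction on $l$, differentiating the bulk equation and using H\"older's inequality. Claim (ii) is Lemma \ref{lem:linear} for $g=Z'(h)\eta$.

By \cite{GS} the projection $\Pi$ onto gradients is bounded on $L^p$, $1<p<\infty$, in a bounded convex domain, with a bound depending on the Lipschitz character. Our domain is locally a small Lipschitz perturbation of a convex one. By localization the bound holds for $\Omega$, uniformly in $\mu$. Together with the trace theorem it gives
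\begin{equation}\label{neumann}
\|\nabla\Phi_\eta\|_{L^{n/a}}\le C\|\eta\|_{L^{d/a}},\qquad 0<a<d.
\end{equation}
Pull the Neumann problem back by $x\mapsto x+\tilde\eta\,\pa_z$. Then $M^{(l)}$ is a sum of terms
\[
\int\nabla\Phi_{\eta_{l+1}}\cdot A_1\Pi A_2\cdots\Pi A_p\nabla\Phi_{\eta_{l+2}}\,dx,
\]
where the matrices $A_i$ are multilinear in the $(\tilde\eta_j,\nabla\tilde\eta_j)$. H\"older's inequality gives (iii). For the last claim we test with a bump of height one and radius $\delta$, extended as a bump in $\R^n$. It contributes the factor $\delta^{d-\alpha}$, which characterizes $C^{-\alpha}$.
\end{proof}

In the next lemma it is essential that the coefficient $o(1)$ is small in the dimension.

\begin{lemma}\label{lem:top}
There is $C_1$ such that $X(\eta)^2:=V''[\eta,\eta]+C_1\|\eta\|_{H^{1/2}}^2\simeq\|\eta\|_{H^1}^2$. Along an admissible path $Z=\bar Z_b+g$,
\[
\frac{|V'''[\dot h,\eta,\eta]|}{X(\eta)^2}+\frac{|M'[\dot h;\eta,\eta]|}{M[\eta,\eta]}\le o(1)\frac{|\dot b|}b+C\|\dot g\|_0.
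\]
\end{lemma}

\begin{proof}
Let $-B$ be the bulk part of $\J''$. Let $B_1[\zeta]=\int U_z^2|\nabla\zeta|^2\,dx$, the integral being over a small fixed ball at the tip. If $\zeta=0$ on $\Gamma$, then $B[\zeta]=\int|\nabla\delta U|^2$. Applying this identity to $\zeta$ times a logarithmic cut-off and using Hardy's inequality, we get $B_1[\zeta]\le2B[\zeta]$ when the ball is small.

Let $\chi_1$ be a cut-off at the tip supported well inside the ball. Extend $\chi_1\eta$ by Theorem \ref{thm:static}(a), and extend $(1-\chi_1)\eta$ away from the tip by the trace theorem. Call the sum $g_0$. Then $\hat\eta=Z'(h)\eta$ equals $g_0+\zeta$, where $B[\zeta]=-B[g_0,\zeta]$. Therefore
\[
|B[\hat\eta]|+B_1[\hat\eta]\le C_0d^{-1/2}\int\chi_1^2|\nabla\eta|^2\,dy+C\|\eta\|_{H^{1/2}}^2.
\]
By \eqref{second} this proves the first claim. For large $C_1$ it also gives $B_1[\hat\eta]\le C_0d^{-1/2}X(\eta)^2$, and the integral of $|\nabla\eta|^2$ over the ball is at most $C_0X(\eta)^2$.

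We have $V'''[\dot h,\eta,\eta]=\J'''[\dot Z,\hat\eta,\hat\eta]$ and $\dot Z=(\dot\mu/\mu)\xi+\dot g$, where $\xi=\mu\pa_\mu\bar Z_b$. In the ball $\xi$ is the rescaling of $\omega$, and outside it $\xi=O(b)$. The estimate for $V'''$ follows from \eqref{third} and Theorem \ref{thm:static}(b). For $M'$ we move the domain by the shear $\xi(y,0)\pa_z$, cut off at a fixed distance. Its gradient is at most $C_0\sup r|q''|+C\mu=o(1)$. The terms with $\dot g$ are bounded by its Lipschitz norm.
\end{proof}

\section{Construction of the initial data}

Let $R$ be small, $\tau=R^{3/2}$ and $\mu_0=\tau^{1/\theta}=R^{3/2-o(1)}$. Put $K=\lfloor0.45d\rfloor$, $h_j=\pa_t^jh$ and $f_j=\pa_t^jf$. For a pair $(j,e)$ we write
\[
s=\tfrac32j-e,\qquad [h_j]_e=R^s\|h_j\|_e.
\]
This is the norm of $h_j$ in units where $R=\tau=1$. Along an admissible solution we define $b(t)$ and $g$ by the implicit function theorem:
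\begin{equation}\label{modulation}
Z(h)=\bar Z_b+g,\qquad\ell_\mu(g)=0.
\end{equation}

\begin{proposition}\label{prop:data}
For $\beta\in[1,3]$ there are smooth data and a smooth force $f$, vanishing for $t\ge\tau/10$, which depend continuously on $\beta$ and have the following properties. At $t=0$ the solution of \eqref{eq} satisfies $b=\tau^2$, $\dot b=-\beta\tau$, $\ddot b=2$, $\|g\|_0\le CR$, $\|h_1\|_{3/2}\le CR^{0.7}$ and
\begin{equation}\label{data}
[h_j]_e\le CR^{\min\{1.4,\,s\}}\qquad\text{for }1\le j\le K+1,\quad j\vartheta\le e\le\tfrac d2+2.
\end{equation}
At all times $\|f\|_{C^{-1/4}}+\|f_1\|^*_{3/8}\le C$, $\|f_1\|_{C^{-3/4}}\le C\mu_0^{-1/2}$ and
\begin{equation}\label{force}
R^s\|f_j\|_e^*\le CR^{1.4}\qquad\text{for }j\le K+1,\quad1\le e\le\tfrac d2.
\end{equation}
\end{proposition}

\begin{proof}
\textbf{Step 1: The ansatz.}
Let $b=\tau^2-\beta\tau t+t^2$. Let $\chi_a$ be a smooth cut-off equal to $1$ for $r+u^2\le a$ and to $0$ for $r+u^2\ge3a$. Put
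\[
Z^a=Z_*-\chi_{\mu_0/4}(Z_*-Z_0)+\chi_R(Z_b-Z_0)+(\chi-\chi_R)\,bY.
\]
We add a multiple of a fixed bump away from the tip to make the volume constant. Its coefficient is a multiple of $b$, up to a term whose derivatives of order at most $K+1$ are $O(R^{d/4})$. Let $h^a$ be the trace, and define
\[
w_j=\rho^{-0.51}(\rho+R)^{1.96-3j/2}.
\]
Suppose that $j\le K-1$ and that $\eta_i=O(\rho w_i)$, $2\le i\le j+1$, have mean zero and vanish for $r\le R$. We claim that $h=h^a+\sum_it^i\eta_i/i!$ satisfies
\begin{equation}\label{claim}
\pa_t^j\mathcal P(h)\big|_{t=0}=\text{const}+O(w_j/\rho).
\end{equation}
The initial surface is uniformly smooth at the scale $\rho$. So the bounds on derivatives always follow from local elliptic estimates. Below, $\Phi_Y$ is cut off at $r\simeq\mu_0$.

\textbf{Step 2: The potential terms.}
Extend the $\eta_i$ with the same bounds and include them in $Z^a$. Near the tip $Z_b$ is a critical point and $\Li_0Y=0$. By \eqref{Zstar}, $Z_*$ solves the bulk equation with pressure $-2\Phi_Y+O(\rho^{1/2})$. Hence $\J'(Z^a)$ is this pressure plus a source whose coefficients $(F_0,F_1)$ consist of
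\begin{itemize}
\item the interaction of $Z_*-Z_0$ with $Z_b-Z_0$ and the errors at $\rho\simeq\mu_0$ and $\rho\simeq1$, of size $b\rho^{1-2\gamma}$;
\item the cut-off error at $\rho\simeq R$, of size $(\mu/R)^3$;
\item quadratic terms in $bY$ for $\rho\ge R$, of size $b^2\rho^{-4\theta}$;
\item terms which contain some $\eta_i$.
\end{itemize}
By \eqref{family} the $j$th time derivative of the first three is $O(\tau^{-j}R^{1.96}\rho^{-0.51})$. For $\rho\ge4R$ they are smooth functions of $b\rho^{-2\theta}$, so for $j\ge2$ this derivative is also $O(\rho^{1.49-3j/2})$ there. The last group contributes $O(w_j)$, and nothing if $j\le1$.

In terms of $\delta U=-U_z\,\delta Z$, the $j$th derivative of $Z(h)-Z^a$ solves a Poisson problem with zero boundary values. We use the superharmonic barriers $(|x|^2+\mu_0^2)^{-a/2}$ with $a=0.01$ and, if $j\ge2$, also with $a=\frac32j-1.95<n-2$. The flux is restored by adding a multiple of $U$, which obeys the same bound. By induction on $j$ we get $\pa_t^j(Z(h)-Z^a)=O(\rho w_j)$. For $j=0$ we get $O(R^{1.96}\rho^{0.49})$, which gives $\|g\|_0\le CR$. Therefore
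\[
\pa_t^j\big(H-\tfrac12|\nabla U|^2\big)=-2\delta_{j0}\Phi_Y+O(w_j/\rho).
\]

\textbf{Step 3: The kinetic terms.}
By the proof of Lemma \ref{lem:multi}(iii) and local estimates, a kinetic term whose factors are $O(\rho^{1-e_i})$, $e_i>1$, is a constant plus $O(\rho^{2-\sum e_i-\epsilon})$, for every $\epsilon>0$. We have
\[
h_1=O(\tau\rho^{-\gamma})=O(\rho^{1-\theta}),\qquad h_i=O\big(\rho^{-\gamma}(\rho+R)^{3-3i/2}\big)\quad(i\ge2).
\]
So a term with at least two factors and of total order $j+2$ is $O(\tau^{2-j}\rho^{-2\gamma-\epsilon})$. If $j\ge1$ it is also $O(\rho^{0.46-3j/2})$. Hence it is $O(w_j/\rho)$.

It remains to consider $Mh^a_{j+2}$. For $j\ge1$ we have $h^a_{j+2}=O(\tau^{-j}R^{1.49}\rho^{-2})$, with support in $r\le3R$ apart from the negligible bump. This again gives $O(w_j/\rho)$. For $j=0$ we have $h_2^a=2Y+O(R^{1.49}\rho^{-2}+1)$. The slope of the surface differs from that of the cone by $O(\rho^{2-\gamma}+(\mu_0/\rho)^{2})$. Transplanting $\Phi_Y$ to the drop and estimating the error by \eqref{neumann} and the bound on $\Pi$, we get $Mh_2^a=2\Phi_Y+\text{const}+O(w_0/\rho)$. The two terms with $\Phi_Y$ cancel, and \eqref{claim} follows.

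\textbf{Step 4: Conclusion.}
Apply $G=M^{-1}$ at $t=0$ to \eqref{claim}. In the liquid we use the barriers above, and for $j=0$ also the local barrier $(\mu_0-z)^{0.45}$. The result is $O(w_j/\rho^2)$ and has mean zero. We write it as $\xi_j-\eta_{j+2}$, where both terms have mean zero and obey this bound, $\xi_j=0$ for $r\ge3R$, and $\eta_{j+2}=0$ for $r\le R$. Then $\eta_{j+2}=O(\rho w_{j+2})$. Adding $t^{j+2}\eta_{j+2}/(j+2)!$ to $h$ turns $\pa_t^j\mathcal P(h)|_{t=0}$ into $M\xi_j$ and does not change the lower derivatives. We do this for $j=0,\dots,K-1$ and put
\[
f=\tilde\chi(t/\tau)\sum_{j<K}\frac{t^j}{j!}\,M(h(0))\xi_j,
\]
where $\tilde\chi=1$ near $0$ and $\tilde\chi=0$ beyond $\frac1{10}$.

The solution of \eqref{eq} with data $h^a(0),\dot h^a(0)$ has the same derivatives at $t=0$ as our path, up to order $K+1$. This gives the values of $b,\dot b,\ddot b$. The bounds on $h_j$ follow from \eqref{family} and $(\mu_0/R)^3\le R^{1.49}$. Finally,
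\[
\|\xi_j\|_{L^{d/a}}\le CR^{1.96-3j/2}\max\{R^{a-2.51},\mu_0^{a-2.51}\}\qquad(a\ne2.51).
\]
Lemma \ref{lem:multi}(iii) with $a=\frac54,\frac{19}8,\frac74$ and $a=e+2$ gives the four bounds on $f$.
\end{proof}

\section{First regularity estimates}

Let $k=\lfloor0.44d\rfloor$. For $m\in\{k,K\}$ we define
\begin{gather*}
e_j^m=\max\{j\vartheta,\ \tfrac d2-\tfrac32(m-j)\},\qquad
\En_m=R^{\frac{3m-d}2-\frac54}\big(\|h_m\|_{H^1}+\|h_{m+1}\|_{H^{-1/2}}\big),\\
N_m(t)=\sup_{[0,t]}\Big(\En_m+R^{-5/4}\sum_{j=3}^{m-1}[h_j]_{e_j^m}\Big).
\end{gather*}
The sequence $e_j^m$ is convex and vanishes at $j=0$, so it is superadditive. It equals $j\vartheta$ for $j\le(K+3)/2$. Also $(K+3)\vartheta<\frac d2-3$, and $\frac32j-e_j^m\ge1.49$ for $j\ge3$.

In Sections 6--8 we consider the solution from Proposition \ref{prop:data} on an interval $[0,t_1)$ on which
\begin{equation}\label{W}
1\le-\dot b/\sqrt b\le3
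\end{equation}
and the following a priori bounds hold:
\begin{equation}\label{B}
\|g\|_0\le\varepsilon_0,\qquad1\le\ddot b\le3,\qquad\|h_1\|_\vartheta+\|h_2\|_{2\vartheta}\le|\log R|,\qquad N_k\le1.
\end{equation}
Our goal is to improve \eqref{B} when $R$ is small. By \eqref{W},
\begin{equation}\label{time}
t_1\le2\tau,\qquad\sqrt{b(t')}\ge\tfrac12(t-t')\ \text{ for }t'<t<t_1,\qquad\int_0^{t_1}\mu^{-0.7}\,dt\le CR^{0.4}.
\end{equation}

\begin{lemma}\label{lem:range}
Let $N_m^j$ be defined as $N_m$ with the sum starting at $j$. For $3\le j\le m$ and $e_j^m\le e\le\frac d2$,
\[
[h_j]_e\le CR^{\min\{1.4,s\}}+CR^{\min\{5/4,s\}}N_m^j.
\]
Moreover $\|h_j\|_{9j/8}\le C$ for $j=1,2,3$, and $\|h_1\|_{3/2}\le CR^{0.7}$.
\end{lemma}

\begin{proof}
We use downward induction on $j$. For $e\ge e^m_{j+1}$ we integrate in time, which gives $[h_j-h_j(0)]_e\le C\sup[h_{j+1}]_e$. At both $e=e_j^m$ and $e=e_{j+1}^m$ the left hand side is at most $C(R^{1.4}+R^{5/4}N_m^j)$. We interpolate between these two exponents and use \eqref{data}.

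Similarly $\|h_2-h_2(0)\|_{3\vartheta}\le CR^{5/4}$ and $\|h_1-h_1(0)\|_{2\vartheta}\le C\tau|\log R|$. Interpolating with \eqref{B} we obtain the last claims.
\end{proof}

\begin{lemma}\label{lem:product}
Let $m\ge j_1\ge\dots\ge j_l\ge1$, $l\ge2$ and $J=\sum j_i\le K+3$. Suppose that
\[
E\ge\sum e^m_{j_i},\qquad S:=\tfrac32J-E\ge1.49,\qquad E-\tfrac32(J-j_1)\le\tfrac d2-\tfrac14.
\]
Then there are $e_i\in[e_{j_i}^m,\frac d2]$ with $\sum e_i=E$ and $\prod\|h_{j_i}\|_{e_i}\le C(1+N_m)R^{1.4-S}$.
\end{lemma}

\begin{proof}
We choose $s_i=\frac32j_i-e_i$ with $\sum s_i=S$ and
\[
(\tfrac32j_i-\tfrac d2)_+\le s_i\le\min\{\tfrac32j_i-e_{j_i}^m,\ S-\tfrac14\}.
\]
This is possible. Only the first lower bound can be positive, and it is at most $S-\frac14$. Each upper bound is at least $\frac14$, so by the first assumption they add up to at least $S$.

By Lemma \ref{lem:range} and \eqref{B}, $[h_{j_i}]_{e_i}\le C|\log R|R^{\min\{5/4,s_i\}}$ for $i\ge2$, since $j_i\le(K+3)/2$. For $i=1$ the same holds with the factor $1+N_m$. Finally $\sum\min\{\frac54,s_i\}\ge\min\{S,\frac32\}\ge1.49$.
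\end{proof}

Differentiating \eqref{eq} $j\ge1$ times we obtain
\begin{equation}\label{eqj}
V''h_j+Mh_{j+2}=f_j+R_V^j+R_M^j.
\end{equation}
The terms of $R_V^j$ and $R_M^j$ are derivatives of $V$ and $M$ applied to at least two factors $h_i$. The total order of the factors is $j$ in $R_V^j$ and $j+2$ in $R_M^j$.

\begin{proposition}\label{prop:descent}
For $m\in\{k,K\}$ we have $N_m(t)\le C(R^{0.15}+\sup_{[0,t]}\En_m)$.
\end{proposition}

\begin{proof}
Let $3\le j\le m-1$ and $e=e_j^m$. We apply Lemma \ref{lem:multi}(ii) to \eqref{eqj}. By Lemma \ref{lem:multi} and Lemma \ref{lem:product}, with $(J,E)=(j,e)$ and $(j+2,e+3)$,
\[
R^s\|R_V^j+R_M^j\|_e^*\le C(1+N_m)R^{1.4}.
\]
The only terms not covered by Lemma \ref{lem:product} have the factors $h_m$ and $h_1$. For them we use $\|h_1\|_{3/2}\le CR^{0.7}$. The force obeys the same bound by \eqref{force}. So does $R^s\|h_j\|_{H^1}\le CR^s\|h_j\|_{e_{j+1}^m}$, by Lemma \ref{lem:range}.

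The term $R^s\|Mh_{j+2}\|_e^*$ is bounded by $CR^{5/4}\En_m$ if $j=m-1$, and by $C[h_{j+2}]_{e+3}$ otherwise. Hence $N_m^j\le CN_m^{j+1}+CR^{0.15}(1+N_m)$. We iterate and absorb the last term.
\end{proof}

\begin{proposition}\label{prop:low}
We have $\|g\|_{-3/4}\le C$ and
\begin{equation}\label{low}
\|\dot g\|_0+\|h_1\|_{3/8}+\|h_2\|_{3/2}+\|h_3\|_{11/4}\le C\mu^{-0.7}.
\end{equation}
Moreover $\|g\|_0\le\varepsilon_0/2$, $|\ddot b-2|\le CR^{1/5}$ and $\|h_1\|_\vartheta+\|h_2\|_{2\vartheta}\le C$.
\end{proposition}

\begin{proof}
Write \eqref{eq} as $\J'(Z)=p$, where $p$ is $f$ minus the kinetic terms. By Lemma \ref{lem:range} we have $\|h_j\|_{9j/8}\le C$ for $j\le3$, $\|h_4\|_{9/2}\le CR^{-1/4}$ and $\|h_4\|_5\le C$. Thus Lemma \ref{lem:multi}(iii) gives, modulo constants,
\begin{equation}\label{pressure}
\|p\|_{C^{-1/4}}+\|\dot p\|_{3/8}^*+\|\ddot p\|^*_{2\vartheta}\le C,\qquad\|\ddot p\|_{3/2}^*\le CR^{-1/4}.
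\end{equation}
The $L^1$-norms of $g,\dot g,\ddot g$ are bounded, by Lemma \ref{lem:multi}(i).

Since $\|\J'(\bar Z_b)\|^*_{-3/4}\le C$, Lemma \ref{lem:linear} for the averaged operator gives $\|g\|_{-3/4}\le C$. Hence near the tip the coefficients of the derivatives of $\J$ at $Z$ differ from those of $\J_0$ at $Z_b$ by at most $C\rho^{3/4}$.

Put $\xi=\pa_t\bar Z_b$. With all derivatives of $\J$ taken at $Z$,
\[
\J''\dot g=\dot p-\J''\xi,\qquad
\J''\ddot g=\ddot p-\big(\J''\dot\xi+\J'''[\xi,\xi]\big)-\J'''[\dot g,\dot g+2\xi].
\]
We have $|D\xi|\le C\rho^{-\theta}$ and $|D\dot\xi|\le C\rho^{-2\theta}$. Since $\J_0'(Z_b)=0$ for every $b$, the coefficients of the source $\J''\xi$ are bounded by $C\rho^{3/4-\theta}$, also in the scaled H\"older norm. Those of the bracket are bounded by $C\rho^{3/4-2\theta}$. Differentiating \eqref{modulation} gives
\[
|\ell_\mu(\dot g)|\le C\mu^{3/4-\theta},\qquad|\ell_\mu(\ddot g)|\le C\mu^{3/4-2\theta}+C\mu^{-3/8-\theta}\|\dot g\|_{3/8}.
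\]
Lemma \ref{lem:linear} now yields, in this order,
\[
\|\dot g\|_{3/8}\le C,\qquad\|\ddot g\|_{3/2}\le CR^{-1/4}.
\]
Since $R^{-1}\le\mu^{-0.67}$, we obtain $\|h_1\|_\vartheta\le C$ and the bounds on $h_1,h_2$ in \eqref{low}.

Lemma \ref{lem:multi}(ii) and \eqref{pressure} give $\|h_2\|_{2\vartheta}\le C$. Next we apply Lemma \ref{lem:multi}(ii) to \eqref{eqj} with $j=3$ and $e=\frac{11}4$. The force and the kinetic terms are at most $CR^{-1/2}$, by Lemmas \ref{lem:range} and \ref{lem:product}. The term $R_V^3$ is bounded by
\[
C\|h_1\|_{9/8}\|h_2\|_{3/2}+C\|h_1\|_{9/8}^2\|h_1\|_{3/8}\le C\mu^{-0.7}.
\]
This proves the bound on $h_3$. The same products and Lemma \ref{lem:multi}(iii) give $\|\dot p\|_{C^{-3/4}}\le C\mu^{-0.7}$. Lemma \ref{lem:linear} with $e=0$ completes the proof of \eqref{low}.

On $\{\rho\le\rho_0\}$ the norm $\|g\|_0$ is at most $C\rho_0^{3/4}$. On the complement it is at most $C(\rho_0)R^{0.4}$, by \eqref{low} and \eqref{time}. Choosing first $\rho_0$ and then $R$ we get $\|g\|_0\le\varepsilon_0/2$.

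Finally we use $|\ell_R(\eta)|\le CR^{-e}\|\eta\|_e$. By \eqref{family} and the bound on $\ddot g$ there is $c\neq0$ such that
\[
|R^{2\theta}\ell_R(h_2)-c\,\ddot b|\le CR^{1/5}.
\]
On the other hand $|\ell_R(h_2-h_2(0))|\le C\tau R^{-3\vartheta}\sup\|h_3\|_{3\vartheta}\le CR^{-7/4}$. Hence $|\ddot b-\ddot b(0)|\le CR^{1/5}$.
\end{proof}

\section{Energy estimates}

\begin{proposition}\label{prop:energy}
We have $\En_K\le CR^{0.05}(\tau/\sqrt b)^{o(1)K}$ and $N_k\le CR^{0.05}$.
\end{proposition}

\begin{proof}
\textbf{Step 1: The energy identity.}
We differentiate \eqref{eq} $K$ times and take $\zeta=h_{K+1}$. The terms $M'[h_{K+1};h_1,\zeta]$ and $-M'[\zeta;h_1,h_{K+1}]$ cancel. We integrate by parts in time in the force term and in all remaining terms in which $\zeta$ is not in a kinetic slot. For the term $M''[h_{K+1},h_K;h_1,h_1]$ we use the symmetry in the first two slots. We obtain
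\begin{multline}\label{identity}
\frac d{dt}\Big(\frac12M[h_{K+1},h_{K+1}]+\frac12V''[h_K,h_K]+\mathcal B\Big)\\
=\Big(K+\frac12\Big)\big(V'''[h_1,h_K,h_K]-M'[h_1;h_{K+1},h_{K+1}]\big)+\mathcal R.
\end{multline}
Apart from the force terms, each term of $\mathcal B$ and $\mathcal R$ has one distinguished factor, which is $h_K$, or $h_{K+1}$ in a kinetic slot. The other factors have orders at most $K$. Let $J$ be their total order, $j_1$ their largest order, and $E$ the total exponent allowed for them by Lemma \ref{lem:multi}. Then
\begin{align*}
\mathcal B:&\quad(J,E)=(K,\tfrac d2)\text{ with }j_1<K,\quad\text{or}\quad(K+2,\tfrac d2+3);\\
\mathcal R:&\quad(J,E)=(K+1,\tfrac d2),\ (K+2,\tfrac{d+3}2)\ \text{ or }\ (K+3,\tfrac d2+3),\quad\text{with }i:=J-j_1\ge2.
\end{align*}

\textbf{Step 2: The error terms.}
Let $L=R^{5/4-(3K-d)/2}$. The distinguished factor has norm at most $LN_K$.

Consider $\mathcal R$. If $i\ge4$, then $i\vartheta\le\frac32(i-1)$ and Lemma \ref{lem:product} applies. If $i=2$ or $3$, we use $\|h_{j_1}\|_{e_{j_1}^K}\le LN_K$. This leaves the exponent $\frac32(i-1)$ for the remaining factors. They are one of
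\[
h_2,\qquad(h_1,h_1),\qquad h_3,\qquad(h_1,h_2),\qquad(h_1,h_1,h_1),
\]
and we give them the exponents $\frac32$, $(\frac98,\frac38)$, $\frac{11}4$, $(\frac98,\frac32)$, $(\frac98,\frac98,\frac38)$ respectively. In the second case at most one $h_1$ is in a kinetic slot. So the exponent $\frac38$ can always be given to a slot which is not kinetic. By \eqref{low} each product is at most $C\mu^{-0.7}$. With \eqref{force} and \eqref{time} we conclude that
\[
\int_0^t|\mathcal R|\,dt'\le CR^{0.15}L^2(1+N_K)^2.
\]

Integration in time gives $\|h_K\|_{H^{-1/2}}\le C\tau L(1+N_K)$. By interpolation,
\begin{equation}\label{half}
\|h_K\|_{H^{1/2}}\le CR^{1/2}L(1+N_K).
\end{equation}
The terms of $\mathcal B$ with $j_1<K$ are covered by Lemma \ref{lem:product}. If $j_1=K$, there are two possibilities. Either there are two factors $h_1$, and we use $\|h_1\|_{3/2}\le CR^{0.7}$. Or the term is
\[
|M'[h_K;h_2,h_K]|\le C\|h_K\|_{H^1}\|h_2\|_{9/4}\|h_K\|_{H^{1/2}}.
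\]
Thus $|\mathcal B|\le CR^{0.15}L^2(1+N_K)^2$.

\textbf{Step 3: Conclusion.}
Let
\[
y(t)=R^{0.1}+L^{-2}\sup_{[0,t]}\big(M[h_{K+1},h_{K+1}]+X(h_K)^2\big).
\]
By Proposition \ref{prop:descent}, $(1+N_K)^2\le CR^{-0.1}y$. We integrate \eqref{identity} and use \eqref{data}, \eqref{low}, \eqref{half} and Lemma \ref{lem:top}. This gives
\[
y(t)\le R^{0.1}+CR^{0.05}y(t)+o(1)K\int_0^t\frac{|\dot b|}b\,y\,dt'.
\]
The second term is absorbed when $R$ is small. Since $b$ is decreasing, Gr\"onwall's inequality proves the first claim.

We have $K-k\ge d/200$. For large $d$ the exponent $o(1)K$ is therefore less than $K-k-1$. By Taylor's formula, \eqref{data} and \eqref{time},
\[
\En_k(t)\le CR^{0.15}+C\int_0^t\Big(\frac{t-t'}\tau\Big)^{K-k-1}\En_K(t')\,\frac{dt'}\tau\le CR^{0.05}.
\]
Proposition \ref{prop:descent} gives the second claim.
\end{proof}

\section{Higher regularity estimates}

\begin{proposition}\label{prop:cont}
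If $\inf_{[0,t_1)}b>0$, then the solution extends smoothly beyond $t_1$.
\end{proposition}

\begin{proof}
Constants may now depend on $R$ and $\inf b$. So Lemma \ref{lem:multi} holds for all exponents by the local theory, and (ii) holds for every $0<e\le\frac d2$. Consider the statement
\[
(S_{m,\lambda})\qquad\|h_{m+1}\|_{H^{-1/2}}+\sum_{j=1}^m\|h_j\|_{e_j}\le C,\qquad e_j=\max\{j\lambda,\tfrac d2-\tfrac32(m-j)\}.
\]
We have proved $(S_{K,\vartheta})$.

We first lower $\lambda$. Let $0<\lambda'<\lambda\le\vartheta$ with $\lambda-\lambda'\le\frac1{2m}$, and let $e_j'$ be the corresponding exponents. In the kinetic terms of \eqref{eqj} we use the old exponents, raised to $1.1$ in the kinetic slots when necessary. Their sum is at most
\[
\max\{e_{j+2},\ e_{j+1}+1.1,\ e_j+2.2\}\le e_j'+3.
\]
The term $R_V^j$ only contains orders less than $j$. Hence $(S_{m,\lambda'})$ follows by upward induction on $j$. After finitely many steps $\lambda$ is as small as we please.

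We next raise $m$, for very small $\lambda$. We repeat Propositions \ref{prop:descent} and \ref{prop:energy} at order $m+1$. In each error term all factors but the largest and the distinguished one are bounded in $W^{1,p}$ for every $p<\infty$. Therefore the exponents in $R_V^j$, $R_M^j$ and $\mathcal B$ have strict slack. Let $N$ be the norm in $(S_{m+1,\lambda})$. Interpolating with $(S_{m,\lambda})$, we bound $R_V^j$ and $R_M^j$ by $\delta N+C_\delta$, and $\mathcal B$ by $\delta N^2+C_\delta$. The right hand side of \eqref{identity} is at most $C(1+N)^2$, by Lemma \ref{lem:top} and \eqref{low}. Gr\"onwall's inequality gives $(S_{m+1,\lambda})$.

Thus every $h_j$ is bounded in every $W^{1,p}$. By Lemma \ref{lem:multi}(iii) and Schauder estimates every $h_j$ is bounded in $C^{1,1/4}$. The equation
\[
H=f+\tfrac12|\nabla U|^2-\pa_t\Phi-\tfrac12|\nabla\Phi|^2+c(t)
\]
and its time derivatives then improve $C^{l,1/4}$ to $C^{l+1,1/4}$ for every $l\ge1$. So $h$ is smooth up to $t_1$, and Lemma \ref{lem:local} applies.
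\end{proof}

\section{Proof of the Main Theorem}

\begin{proof}[\textbf{Proof of the Main Theorem}]
Fix $d$ large and then $R$ small. For $\beta\in[1,3]$ consider the solution from Proposition \ref{prop:data}. It satisfies \eqref{B} strictly at $t=0$. By Propositions \ref{prop:low}, \ref{prop:energy} and \ref{prop:cont}, it stays smooth and satisfies \eqref{B} strictly until either \eqref{W} fails or $b$ tends to zero. By \eqref{time} one of these happens no later than $2\tau$.

The function $\omega_0=-\dot b/\sqrt b$ satisfies $\omega_0(0)=\beta$ and
\[
\sqrt b\,\dot\omega_0=\tfrac12\omega_0^2-\ddot b.
\]
The right hand side is negative when $\omega_0=1$ and positive when $\omega_0=3$. Let $I_-$ and $I_+$ be the sets of $\beta$ for which $\omega_0$ leaves $[1,3]$ through $1$ and through $3$ while $b>0$. They are disjoint, with $1\in I_-$ and $3\in I_+$. By transversality and Lemma \ref{lem:local} they are open in $[1,3]$. Hence some $\beta$ belongs to neither of them.

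For this $\beta$ the solution is smooth on an interval $[0,T)$, with $T\ge2\tau/3$, and
\[
\tfrac14(T-t)^2\le b(t)\le\tfrac94(T-t)^2.
\]
For $t\ge\tau/10$ the force vanishes. We take $\tau/10$ as the initial time and obtain a smooth solution of \eqref{system}.

By \eqref{low} and \eqref{time}, $g$ converges as $t\to T$, uniformly on $\Gamma$ and in $C^1$ away from the tip. Together with $\|g\|_0\le\varepsilon_0$ this gives (i). By Proposition \ref{prop:low} and \eqref{Zstar}, near the tip
\[
|D(Z-Z_b)|\le C\rho^{3/4}.
\]
Since $\mu=b^{1/(1+\gamma)}$, this gives (ii). Letting $t\to T$ we get $|D(Z-Z_0)|\le C(r+u^2)^{3/4}$. As $|\nabla U|^2=(1+|\nabla_yZ|^2)/Z_u^2$, this gives (iii).

Finally, by (ii) the slope of $h$ changes by a fixed amount between $r=0$ and $r=\mu$. Hence the maximal curvature is at least $c\mu^{-1}$ and the $C^{1,\alpha}$-norm is at least $c\mu^{-\alpha}$. At the tip $|\nabla U|\simeq\mu^{-1/2}$.
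\end{proof}

\end{document}
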